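# An Ax–Schanuel theorem for systems of linear difference equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an Ax–Schanuel theorem, with derivatives of all orders, for systems $y(z+1)=A(z)y(z)$ of arbitrary size, where $A$ is a rational matrix whose value at infinity is invertible and diagonalizable. It applies to all solutions of at most exponential growth in vertical strips, evaluated at arbitrary holomorphic functions. We deduce independence results for parameters that do not commute with the shift and for any number of incommensurable shifts.

## 1. Introduction

The Galois theory of Hardouin and Singer [HS] detects algebraic relations among the derivatives of solutions of a linear difference equation. That of Ovchinnikov and Wibmer [OW] does the same for their transforms under an endomorphism $\sigma$ commuting with the shift. Both address special cases of one question: which algebraic relations hold among the functions $f_i^{(j)}(t_i)$, if the $f_i$ solve linear difference equations and the $t_i$ are *arbitrary* holomorphic functions? We treat this question for systems of any order that are generic at infinity in the sense of Birkhoff [Bi] (Definition 2.1).

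Our main result is Theorem 2.17. Let $t_1,\dots,t_n$ be non-constant holomorphic functions satisfying no relation $t_i=qt_j+c$ with $i\neq j$, $q\in\mathbb Q$, $c\in\mathbb C$. For each $i$, let $f_i$ be a tuple of $d_i$ differentially independent solutions of at most exponential growth in vertical strips. Then, for all $m\ge0$,
$$\operatorname{trdeg}_{\mathbb C}\mathbb C\big(t_i,\ f_i^{(j)}(t_i)\ :\ i\le n,\ 0\le j\le m\big)\ \ge\ (m+1)\sum_i d_i+\operatorname{rank}(\mathrm dt_1,\dots,\mathrm dt_n).$$
Thus every failure of the Ax–Schanuel inequality with non-constant arguments comes from a differential relation among functions $f(qz+c)$ of one variable, which is the setting of [HS, OW]. No assumption is made on the Galois groups.

Ax–Schanuel theorems are known for the exponential function [Ax], the modular function [PT] and many other solutions of differential equations [BCFN]. Our functions satisfy no differential equation, and their difference equations need not induce any symmetry of the field generated by the $f_i(t_i)$. We construct symmetries from the Stokes phenomenon instead. The proof borrows differential forms from Ax, logarithms of Stokes automorphisms from Écalle [Ec], the pattern of the Ramis density theorem (see [PS2]), and valued fields from Robinson [Ro]. The Stokes phenomenon was used to separate compositions of divergent solutions of differential equations with polynomials in [RSS].

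For equations of arbitrary order, the closest earlier results concern solutions in $\mathbb C((1/z))$. A non-rational solution is differentially transcendental [ADH], and two non-rational solutions for two incommensurable shifts are algebraically independent [ADHW]. The second result rests on [OW]. Neither needs our hypothesis at infinity, which we have not been able to remove. For the gamma function, which corresponds to order one, a statement of Ax–Schanuel type is conjectured in [EP], bialgebraic varieties are studied in [EPZ], and an Ax–Lindemann–Weierstrass theorem over the field of periodic functions is proved in [DP].

As applications, we obtain differential independence at all separated differentially algebraic arguments (Corollary 3.2). We also treat the question of [OW] for rational maps $\sigma$ that do not commute with the shift (Corollary 3.3). For our class of systems, Theorem 3.4 extends [ADHW] to any number of shifts, to all derivatives, and to arbitrary formal arguments with a pole.

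Definitions and classical results are collected in §§2.1 and 2.2. The density theorem is proved in §2.3. Formal arguments $t_i$ are treated in §2.4 and holomorphic ones in §2.5. The applications are in §3.

## 2. The Ax–Schanuel theorem

### 2.1. Basic definitions and preliminaries

Transcendence degrees and differential independence are over $\mathbb C$ unless stated otherwise. For a tuple or matrix $f$, let $\mathbb C\langle f\rangle$ be the differential field it generates and $J_mf=(f,f',\dots,f^{(m)})$. In dimension estimates, $O(1)$ is bounded as $m\to\infty$. If $\mathbb C\langle f\rangle$ has differential transcendence degree $d$, then [Ko, Ch. II, §12]
$$\operatorname{trdeg}\mathbb C(J_mf)=dm+O(1).\tag{1}$$

**Definition 2.1.** A *Birkhoff system* is a system $y(z+1)=A(z)y(z)$ in which $A\in\mathrm{GL}_r(\mathbb C(z))$ is regular at $\infty$ and $A(\infty)$ is invertible and diagonalizable. A solution $y$, meromorphic on $\mathbb C$, is *tame* if, for some $C$,
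$$\|y(z)\|\le e^{C|\operatorname{Im}z|}\qquad(0\le\operatorname{Re}z\le1,\ |\operatorname{Im}z|\ge C).$$
We denote by $\mathcal B$ the field of meromorphic functions on $\mathbb C$ that are differentially algebraic over the differential field generated by the coordinates of the tame solutions of all Birkhoff systems.

If $y$ is a tame solution, $q\in\mathbb Z\smallsetminus\{0\}$ and $c\in\mathbb C$, then $y(qz+c)$ is a tame solution of a system with value $A(\infty)^q$ at infinity. So $\mathcal B$ is stable under these substitutions.

**Example 2.2.**

1. For $0<|a|<1$, the function $z\mapsto{}_2F_1(z,b;c;a)$ lies in $\mathcal B$. It is entire of exponential type, and its contiguity relation has characteristic roots $1$ and $1/(1-a)$.
2. The vector $(\Gamma'/\Gamma,1)$ is a tame solution of a system with $A(\infty)=1$, so $\Gamma\in\mathcal B$. Dividing by a power of $\Gamma$, we see that $\mathcal B$ contains the tame solutions of every polynomial system with invertible diagonalizable leading coefficient.

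Elements $t_1,\dots,t_n$ of a field containing $\mathbb C$ are *separated* if $t_i\notin\mathbb C$ and $t_i-qt_j\notin\mathbb C$ for all $i\ne j$ and $q\in\mathbb Q$.

**Definition 2.3.** A *jet family* in a field $\kappa\supset\mathbb C$ consists of elements $t_\alpha,y_{\alpha j}\in\kappa$, where $1\le\alpha\le N$ and $j\ge0$. Its *contact forms* are
$$\omega_{\alpha j}=\mathrm dy_{\alpha j}-y_{\alpha,j+1}\,\mathrm dt_\alpha\in\Omega_{\kappa/\mathbb C}.$$
A *contact derivation* is a $\mathbb C$-derivation of $\kappa$ annihilating all $\omega_{\alpha j}$. The family is

- *free* if the $\omega_{\alpha j}$ are linearly independent;
- *almost free* if $\operatorname{trdeg}\mathbb C(y_{\alpha j}:j\le m)\ge Nm-O(1)$;
- *critical* if it is not free, but becomes free when any one index $\alpha$ is removed.

These properties do not change when $\kappa$ is enlarged. A family is almost free if and only if, for some $j_0$, the $y_{\alpha j}$ with $j\ge j_0$ are algebraically independent. If $f_i=(f_{il})_l$ are tuples of functions or series, then $(t_i,f_i)_i$ denotes the family indexed by $\alpha=(i,l)$ with $t_\alpha=t_i$ and $y_{\alpha j}=f_{il}^{(j)}(t_i)$.

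**Lemma 2.4.** *Let $\Theta\subset\kappa^N$ be the space of vectors $(\delta t_\alpha)_\alpha$, where $\delta$ runs over the contact derivations.*

1. *A free family satisfies $\operatorname{trdeg}\mathbb C(t_\alpha,y_{\alpha j}:j\le m)\ge N(m+1)+\dim\Theta$. In particular, it is almost free.*
2. *If $\Theta$ contains a vector with no zero coordinate, then an almost free family is free.*
3. *A critical family has $\dim\Theta\le1$.*

*Proof.* (1) The transcendence degree is the dimension of the span of the $\mathrm dt_\alpha$ and the $\omega_{\alpha j}$, $j\le m$. The pairing of this span with the contact derivations has rank $\dim\Theta$ and annihilates the $N(m+1)$ independent forms $\omega_{\alpha j}$.

For the other parts, note that the Lie derivative along a contact derivation $\delta$ satisfies
$$\mathcal L_\delta(c\,\omega_{\alpha j})=\delta(c)\,\omega_{\alpha j}+c\,\delta(t_\alpha)\,\omega_{\alpha,j+1}.\tag{2}$$

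(2) Choose $\delta$ with all $\delta t_\alpha\ne0$. By (2), $\mathcal L_\delta$ raises the order of a non-trivial relation among the contact forms by exactly one. So one relation yields $m-O(1)$ independent relations of order at most $m$. The transcendence degree in (1) is then at most $(N-1)m+O(1)$.

(3) Otherwise there is a contact derivation with $\delta t_1=0$ and $\delta t_\beta\ne0$ for some $\beta$. A non-trivial relation involves every index. Its images under the powers of $\mathcal L_\delta$ are independent relations, because their orders in the index $\beta$ increase. Their orders in the index $1$ stay bounded. So some non-trivial combination omits the index $1$, a contradiction. ∎

**Lemma 2.5.** *Let $F_i$ be differential fields of functions or series in $z$, of differential transcendence degrees $d_i<\infty$, embedded in a common field by the substitutions $z=t_i$. Suppose that, for some finite tuples $g_i$ from $F_i$,*
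$$\operatorname{trdeg}\mathbb C\big((J_mg_i)(t_i):i\le n\big)\ge m\sum_id_i-O(1).$$
*Then $(t_i,f_i)_i$ is almost free for all differentially independent tuples $f_i$ from $F_i$.*

*Proof.* We may enlarge $f_i$ to a differential transcendence basis. By (1), $\mathbb C(J_mf_i,J_mg_i)$ then has bounded transcendence degree over $\mathbb C(J_mf_i)$. ∎

**Lemma 2.6.** *Let $\mathbb F$ be a differential field with constants $\mathbb C$, let $V\subset\mathbb F$ be a finite-dimensional $\mathbb C$-space, and let $u_1,\dots,u_s\in\mathbb F$ be distinct. For all but finitely many $b\in\mathbb C$, the following holds: if $e_i\in\mathbb F^\times$ and $e_i'=bu_ie_i$, then the sum $\sum Ve_i$ is direct.*

*Proof.* Let $(v_l)$ be a basis of $V$. The Wronskian of the $v_le_i$, divided by $\prod e_i^{\dim V}$, is a polynomial in $b$ over $\mathbb F$. We must show that this polynomial is non-zero.

Regard $b$ as a constant indeterminate, and let $\mathbb F'$ be the field of Puiseux series in $1/b$ over $\mathbb F$. Take the $e_i$ in a Picard–Vessiot extension of $\mathbb F'$. Logarithmic derivatives in $\mathbb F'$ have degree at most $0$ in $b$, so no $b(u_i-u_j)$ with $i\neq j$ is one. Differentiating a shortest relation now shows that the $e_i$ are linearly independent over $\mathbb F'$. Hence the $v_le_i$ are linearly independent over the constants, and their Wronskian is non-zero. ∎

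### 2.2. Review of the classical asymptotic theory

Fix a Birkhoff system. We use the following result; see [BF] and [PS1, Chs. 6–9].

**Theorem 2.7.** *There is a formal fundamental matrix $\hat H(z)z^Le^{Mz}$, where $\hat H\in\mathrm{GL}_r(\mathbb C((1/z)))$ and $L$, $M=\operatorname{diag}(M_1,\dots,M_r)$ are commuting constant matrices. The series $\hat H$ is $1$-summable in all directions $\eta\in\mathbb R$ outside a countable set.*

We call these directions *regular*. For regular $\eta$, the sum $H_\eta$ is holomorphic on a sector at infinity of opening greater than $\pi$ bisected by $\arg z=\eta$, where it has $\hat H$ as its Gevrey-$1$ expansion. Two sums differ by $O(e^{-c|z|})$, $c>0$, near every direction common to their sectors. Summation is an injective homomorphism commuting with differentiation and with the shift.

The matrix $Y_\eta=H_\eta z^Le^{Mz}$, with $\arg z$ chosen around $\eta$, therefore solves the system. Its sector contains a real direction, so the equation extends it meromorphically to $\mathbb C$.

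**Lemma 2.8.** *The columns of $Y_\eta$ are tame. Every tame solution has the form $Y_\eta p$ with $p\in\mathbb C(e^{2\pi\mathrm iz})^r$.*

*Proof.* The matrices $Y_\eta^{\pm1}$ grow at most exponentially on a subsector around a real direction. A point of the strip $0\le\operatorname{Re}z\le1$ reaches this subsector in $O(|\operatorname{Im}z|)$ unit steps, and $A^{\pm1}$ are bounded near $\infty$. So $Y_\eta^{\pm1}$ satisfy the estimate of Definition 2.1. For tame $y$, the periodic vector $Y_\eta^{-1}y$ is thus a meromorphic function of $e^{2\pi\mathrm iz}$ with at most poles at $0$ and $\infty$. ∎

We fix one of the $Y_\eta$ and call it $Y$. The fields $\mathbb C\langle\hat H\rangle$, $\mathbb C\langle H_\eta\rangle$ and $\mathbb C\langle Y\rangle$ have the same differential transcendence degree, denoted by $d$.

We also need summation in a second variable $x\to0$. Let $\mathcal A$ be the sheaf, on the circle of directions, of holomorphic functions with an asymptotic expansion in $\mathbb C((x))$. For an integer $k\ge1$, let $\mathcal A_k$ be the ideal of functions that are locally $O(\exp(-c|x|^{-k}))$ for some $c>0$. We use two facts (see [MR] or [PS2, Ch. 7]).

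- *Ramis–Sibuya theorem.* A global section of $\mathcal A/\mathcal A_k$ is determined by its expansion.
- *Relative Watson lemma.* The sheaf $\mathcal A_k/\mathcal A_{k+1}$ has no non-zero section on an open arc of length greater than $\pi/k$.

Fix $k$. Let $K_\theta$ consist of the expansions of those global sections of $\mathcal A/\mathcal A_k$ that lift to $\mathcal A/\mathcal A_{k+1}$ on a neighbourhood of the arc $[\theta-\frac\pi{2k},\theta+\frac\pi{2k}]$. By the two facts, the lift is determined by the series $f$, and we denote it by $\mathcal S_\theta f$. The set $K_\theta$ is a differential subfield of $\mathbb C((x))$, stable under substitution into convergent series, and $\mathcal S_\theta$ respects all these operations.

Finally, consider the differential ring of formal expressions
$$\mathbb U=\mathbb C((x))\big[\log x,\ x^c,\ e^\mu\ :\ c\in\mathbb C,\ \mu\in x^{-1}\mathbb C[x^{-1}]\big].$$
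It is a domain with no non-zero proper differential ideal, and its fraction field $\mathbb F$ has constants $\mathbb C$ [PS2, §3.2].

### 2.3. Density of the Stokes Lie algebra

An *exponential matrix of frequency $\lambda$* is a function $Ce^{\lambda z}$, where $C$ is constant and $C_{ab}=0$ unless $\lambda\in M_a-M_b+2\pi\mathrm i\mathbb Z$. Products and commutators of exponential matrices are exponential. The frequencies of non-zero ones lie in a finite union $\Lambda$ of cosets of $2\pi\mathrm i\mathbb Z$.

Take regular directions $\eta_\nu=\eta_0-\nu\pi/4$, $0\le\nu\le8$, and a non-real ray between each pair $\eta_\nu,\eta_{\nu+1}$. Put
$$U_\nu=H_{\eta_\nu}z^L=Y_{\eta_\nu}e^{-Mz},\qquad S_\nu=U_\nu^{-1}U_{\nu+1}.$$
These matrices are meromorphic on $\mathbb C$. By Lemma 2.8, $e^{-Mz}S_\nu e^{Mz}$ is rational in $e^{2\pi\mathrm iz}$. Expand it in whichever of $e^{\pm2\pi\mathrm iz}$ decays along the chosen ray.

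The matrix $S_\nu-1$ is asymptotic to zero on that ray, so the leading term of each non-zero entry decays there. Hence, far out near the ray, $S_\nu-1$ and $\log S_\nu$ are absolutely convergent series of exponential matrices of distinct frequencies. These frequencies lie in a semigroup generated by finitely many $\lambda\in\Lambda$ for which $e^{\lambda z}$ decays along the ray.

**Proposition 2.9.** *Let $\mathfrak L$ be a Lie algebra spanned by exponential matrices and containing all terms of $\log S_0,\dots,\log S_7$. Let $\mathfrak l_m$ be its image in $\mathfrak{gl}_r(\mathbb C[\xi]/\xi^{m+1})$ under $B(z)\mapsto B(\xi)$. Then $\dim\mathfrak l_m\ge dm-O(1)$.*

*Proof.* The complex algebraic group $\mathcal G=\mathrm{GL}_r(\mathbb C[\xi]/\xi^{m+1})$ has rank $r$. Let $\mathcal G_1$ be the smallest algebraic subgroup whose Lie algebra contains $\mathfrak l_m$. It is connected, and its derived group has Lie algebra $[\mathfrak l_m,\mathfrak l_m]$ [Bo, §7]. Its abelianization is the product of a torus of dimension at most $r$ and a vector group. By minimality, $\mathfrak l_m$ maps onto the Lie algebra of the vector group. Hence
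$$\dim\mathcal G_1\le\dim\mathfrak l_m+r.$$

Far out near the $\nu$-th ray we have $\log S_\nu(z+\xi)\in\mathfrak l_m$. So $S_\nu(z+\xi)\in\mathcal G_1$ there, and by continuation for generic $z$. In particular, $\mathcal G_1$ contains $S_0\cdots S_7=U_0^{-1}U_8=e^{-2\pi\mathrm iL}$.

By Chevalley's theorem [Bo, §5], $\mathcal G_1$ is the stabilizer of a line $[v]$ in a representation $\varrho$ of $\mathcal G$. The map
$$\Phi(z)=\varrho(U_\nu(z+\xi))[v]=\varrho\big(H_{\eta_\nu}(z+\xi)(1+\xi/z)^L\big)\,\varrho(z^L)[v]$$
to projective space is meromorphic on $\mathbb C$ and independent of $\nu$.

Since $v$ is an eigenvector of $\varrho(e^{-2\pi\mathrm iL})$, it is a sum of eigenvectors of $\mathrm d\varrho(L)$ with eigenvalues congruent modulo $\mathbb Z$. So $\varrho(z^L)[v]$ is rational in $z$. The affine coordinates of $\Phi$ therefore have expansions in $\mathbb C((1/z))$ on sectors covering a neighbourhood of $\infty$, and $\Phi$ is rational.

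Thus $U_0(z+\xi)$ lies in a coset of $\mathcal G_1$ defined over $\mathbb C(z)$, and $\operatorname{trdeg}\mathbb C(J_mU_0)\le\dim\mathcal G_1+1$. Now apply (1). ∎

### 2.4. Formal arguments

Throughout this subsection, $t_1,\dots,t_n\in\mathbb C((x))$ are separated, and each has a pole or a zero at $x=0$.

- If $t_i$ has a pole, put $s_i=1/t_i$ and $G_i=\hat H$.
- If $t_i$ has a zero, put $s_i=t_i$ and let $G_i$ be the Laurent expansion of $Y$ at $0$.

Let $g_i$ be a non-empty differentially independent tuple of entries of $G_i$. **We assume that $(t_i,g_i)_i$ is critical.** After a change of uniformizer, we may assume that $s_n$ is a power of $x$.

**Remark 2.10.** Our goal is to show that no $t_i$ has a pole. Criticality makes the $t_i$ an isolated solution of equations built from the $G_i$, so the $t_i$ inherit summability. Comparing their sums in neighbouring directions gives derivations that preserve every algebraic relation. At high frequencies these derivations test the indices $i$ separately, and Proposition 2.9 shows that there are too many of them.

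For a polynomial $P$ in the $t_i$ and the $g_{il}^{(j)}(t_i)$, let $\partial P/\partial t_i$ be its total derivative with respect to $t_i$. Suppose that $a\in\mathbb C((x))^n$ satisfies $\sum a_i\,\partial P/\partial t_i=0$ for every $P$ vanishing on the family. Then $t_i\mapsto a_i$ extends to a contact derivation. By Lemma 2.4(3), these vectors $a$ form the line spanned by $(\mathrm dt_i/\mathrm dx)_i$. So there are $P_1,\dots,P_{n-1}$ vanishing on the family with
$$\det(\partial P_l/\partial t_i)_{i,l<n}\ne0.\tag{3}$$

A *determination* at a direction $\vartheta$ is a choice, for each $t_i$ with a pole, of a sum $H_\eta$ whose sector contains the direction of the leading term of $t_i$ on $\arg x=\vartheta$. Replacing $G_i$ by this sum, or by $Y$ if $t_i$ has a zero, turns $(P_l)$ into a vector $\tilde P$ of analytic functions of $n$ variables.

**Lemma 2.11.** *For each determination, there are $\tilde t_i\in\mathcal A_\vartheta$ with expansions $t_i$ such that $\tilde t_n=t_n$ and $\tilde P(\tilde t)=0$. Moreover, there is a constant $c$ such that every $u\in\mathcal A_\vartheta^n$ with the same expansions and with $u_n=t_n$ satisfies*
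$$|u-\tilde t|\le|x|^{-c}\,|\tilde P(u)|\tag{4}$$
*for small $x$ near $\vartheta$. If no $t_i$ has a pole, then all $t_i$ converge.*

*Proof.* Write $(P_l)$ in independent variables $X_i$ standing for the $s_i$, and clear denominators by a monomial. This gives $F\in\mathbb C[[X]]^{n-1}$ with $F(s)=0$. By (3), its Jacobian $D$ at $s$ with respect to $X_1,\dots,X_{n-1}$ is invertible over $\mathbb C((x))$.

Choose a Laurent polynomial matrix $Q$ with $QD\equiv1\bmod x$. Let $\ell$ exceed the pole order of $Q$ and the orders of all $s_i$. Write $s=\bar s+x^\ell\hat\zeta$, with $\bar s$ polynomial, $\hat\zeta(0)=0$ and $\hat\zeta_n=0$. For $\zeta=(\zeta_1,\dots,\zeta_{n-1},0)$, Taylor's formula at $s$ gives
$$\Psi(x,\zeta):=x^{-\ell}Q(x)F(\bar s+x^\ell\zeta)=\zeta+O(x).$$

Under a determination, $\Psi$ becomes a holomorphic function with this expansion, uniformly for $|\zeta|\le1$. By the Cauchy estimates, for small $x$ the map $\zeta\mapsto\zeta-\Psi(x,\zeta)$ is a $\frac12$-contraction of the ball $|\zeta|\le\frac12$. Its fixed point $\tilde\zeta(x)$ is holomorphic, and $|\zeta-\tilde\zeta|\le2|\Psi(x,\zeta)|$ on the ball. Applied to the truncations of $\hat\zeta$, this inequality shows that $\tilde\zeta$ has expansion $\hat\zeta$. It also gives (4). If there are no poles, the argument takes place on a full disc around $x=0$. ∎

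From now until Theorem 2.14, suppose that some $t_i$ has a pole. Let $k$ be the least pole order that occurs, and let $T$ be the set of indices attaining it. For $i\in T$, let $p_i=a_ix^{-k}+\cdots\in x^{-1}\mathbb C[x^{-1}]$ be the polar part of $t_i$. Fix $\log a_i$ and put $\eta_i(\theta)=\operatorname{Im}\log a_i-k\theta$.

Let $E\subset\mathbb C((x))$ be the field generated over $\mathbb C$ by $x$, all $t_i$, the entries of all $G_i^{(j)}(t_i)$, and the series
$$\log(x^kt_i),\qquad(x^kt_i)^c,\qquad e^{c(t_i-p_i)}\qquad(i\in T,\ c\in\mathbb C).$$

**Lemma 2.12.** *If $\eta_i(\theta)$ is regular for all $i\in T$, then $E\subset K_\theta$. Locally, $\mathcal S_\theta$ is computed by any determination that uses $H_{\eta_i(\theta)}$ for $i\in T$.*

*Proof.* Consider two determinations at the same direction. At a common argument with expansion $t_i$, the two versions of $G_i^{(j)}$ agree modulo $\mathcal A_k$, and modulo $\mathcal A_{k+1}$ if $i\notin T$. By (4), the two versions of $\tilde t$, and hence of the $G_i^{(j)}(\tilde t_i)$, agree modulo $\mathcal A_k$. They agree modulo $\mathcal A_{k+1}$ if the determinations coincide on $T$.

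The sums $H_{\eta_i(\theta)}$, $i\in T$, can be used throughout a neighbourhood of $[\theta-\frac\pi{2k},\theta+\frac\pi{2k}]$. So $t_i$ and the entries of $G_i^{(j)}(t_i)$ lie in $K_\theta$. The remaining generators arise by substitution into convergent series. ∎

Put $E_0=E[\log x,x^c:c\in\mathbb C]$ and $E_*=\bigoplus_\mu E_0e^\mu\subset\mathbb U$. Let $\Xi$ be an $r\times r$ matrix of differential indeterminates for $\partial=\mathrm d/\mathrm dz$. Let $\mathcal R_i$ be the ring of differential polynomials in $\Xi$ with coefficients in $\mathbb C[\log z,z^c,e^{cz}:c\in\mathbb C]$ if $i\in T$, and in $\mathbb C[z]$ otherwise. Substituting $\Xi=G_i$ and then $z=t_i$ defines a homomorphism
$$\operatorname{ev}_i:\mathcal R_i\to E_*.$$

For an exponential matrix $B$, let $\partial_B$ be the derivation that commutes with $\partial$, annihilates the coefficients, and satisfies $\partial_B\Xi=\Xi z^LBz^{-L}$. Then $[\partial_B,\partial_{B'}]=\partial_{[B,B']}$.

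A *symmetry of degree $\mu$* is a $\mathbb C$-derivation $\Delta$ of $E_*$, together with exponential matrices $B_i$, such that
$$\Delta\circ\operatorname{ev}_i=\operatorname{ev}_i\circ\,\partial_{B_i}+\Delta(t_i)\,\operatorname{ev}_i\circ\,\partial\qquad(1\le i\le n).\tag{5}$$
We require that $B_i=0$ unless $i\in T$ and the frequency $\lambda_i$ of $B_i$ satisfies $\lambda_ip_i=\mu$.

Applying (5) twice shows that the commutator of symmetries of degrees $\mu,\mu'$ is a symmetry of degree $\mu+\mu'$, with matrices $[B_i,B_i']$. So, for $i\in T$, the matrices $B_i$ of all symmetries span a Lie algebra $\mathfrak L_i$.

**Lemma 2.13.** *For every $i\in T$, the algebra $\mathfrak L_i$ satisfies the hypothesis of Proposition 2.9 for suitable directions and rays.*

*Proof.* Choose $\theta_\nu=\theta_0+\nu\pi/(4k)$, $0\le\nu\le8$, so that all $\eta_i(\theta_\nu)$ are regular. Fix two consecutive values $\theta,\theta'$. Avoiding a countable set, choose $\vartheta$ between them so that:

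- no $\eta_i(\vartheta)$ is a real direction;
- the map $b\mapsto\operatorname{Re}(be^{-\mathrm ik\vartheta})$ is injective on the group generated by the sets $a_i\Lambda$.

For $i\in T$, let $S^{[i]}$ be the matrix of §2.3 attached to $\eta_i(\theta),\eta_i(\theta')$, expanded along $\eta_i(\vartheta)$. Thus
$$H_{\eta_i(\theta')}=H_{\eta_i(\theta)}\,z^LS^{[i]}z^{-L}.$$
Put $D_i=\partial_{\log S^{[i]}}$, understood termwise, and put $D_i=0$ for $i\notin T$. It suffices to show that every term of $\log S^{[i]}$ belongs to a symmetry.

*Step 1: exponential expansions.* Give $\mu=bx^{-k}+\cdots$ the weight $\operatorname{wt}\mu=-\operatorname{Re}(be^{-\mathrm ik\vartheta})$. The polynomials $\lambda p_i$, with $\lambda$ a frequency of $S^{[i]}$, lie in a monoid $\Pi$ generated by finitely many elements of $\bigcup_i\Lambda p_i$ of positive weight. Let $E_0[[\Pi]]$ be the ring of formal sums $\sum_{\mu\in\Pi}f_\mu e^\mu$ with $f_\mu\in E_0$. It is complete for the weight filtration.

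Extend $\mathcal S_\theta$ at $\vartheta$ by reading $\log x$, $x^c$ and $e^\mu$ as functions. For a holomorphic germ $\varphi$ at $\vartheta$, write $\varphi\approx\sum f_\mu e^\mu$ if, for every $w$,
$$\varphi-\sum_{\operatorname{wt}\mu\le w}\mathcal S_\theta(f_\mu)e^\mu=O\big(\exp(-w|x|^{-k})\big)$$
on some sector around $\vartheta$. The ambiguity of $\mathcal S_\theta$ modulo $\mathcal A_{k+1}$ does not affect this relation, which respects sums and products.

Such expansions are unique. Suppose that $0\approx\sum f_\mu e^\mu\ne0$. By the choice of $\vartheta$, the exponents of the non-zero terms of least weight have a common coefficient $b$ of $x^{-k}$. Divide the sum of these terms by $\exp(bx^{-k})$. This gives a non-zero element of
$$\mathbb T=K_\theta[\log x,\ x^c,\ e^\mu:\deg_{1/x}\mu<k]$$
whose image under $\mathcal S_\theta$ lies in $\mathcal A_k$ at $\vartheta$. The elements with this property form a proper differential ideal of $\mathbb T$. As $\mathbb U$ is a free $\mathbb T$-module, they generate a non-zero proper differential ideal of $\mathbb U$, which is impossible.

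*Step 2: the Stokes automorphism.* Let $h\in E_0[[\Pi]]$ have no constant term. For $f\in\mathcal R_i$, put
$$\operatorname{ev}_i^h(f)=\sum_{j\ge0}\frac{h^j}{j!}\operatorname{ev}_i(\partial^jf),$$
computed in $E_0[[\Pi]]$ with all the $e^\mu$ adjoined. In the equations $P_l=0$, replace each variable $\operatorname{ev}_i(f)$ by $\operatorname{ev}_i^{h_i}(e^{D_i}f)$, where $h_n=0$. By (3) and the formal implicit function theorem, the resulting equations have a unique solution $h_1,\dots,h_{n-1}$ without constant terms.

Let $\tilde t,\tilde t'$ come from determinations at $\vartheta$ that compute $\mathcal S_\theta,\mathcal S_{\theta'}$ and coincide outside $T$. Truncate $h$ at weight $w$, realize it by $\mathcal S_\theta$, and add it to $\tilde t$. Since $e^{D_i}\Xi=\Xi z^LS^{[i]}z^{-L}$ for $i\in T$, Taylor's formula shows that the result solves the equations of the second determination up to $O(\exp(-w|x|^{-k}))$. As $w$ is arbitrary, (4) gives $\tilde t_i'-\tilde t_i\approx h_i$.

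By Taylor's formula again, $\mathcal S_{\theta'}f$ has an expansion with constant term $f$ for each generator $f$ of $E$. By Step 1, taking this expansion is a well-defined homomorphism $\mathfrak s$ on the ring they generate. Non-zero elements go to units, so $\mathfrak s$ extends to $E$. Extend it continuously to $E_0[[\Pi]]$ and to the adjoined exponentials, fixing $\log x$, $x^c$ and $e^\mu$. The same Taylor expansions give
$$\mathfrak s\circ\operatorname{ev}_i=\operatorname{ev}_i^{h_i}\circ\,e^{D_i}.\tag{6}$$

*Step 3: its logarithm.* The operator $\mathfrak s-1$ raises weights, so $\log\mathfrak s$ is a well-defined derivation. Iterating (6) gives, for all integers $c\ge0$,
$$\mathfrak s^c\circ\operatorname{ev}_i=\operatorname{ev}_i^{\,\mathfrak s^c(t_i)-t_i}\circ\,e^{cD_i}.$$
On any element of $\mathcal R_i$, and up to any fixed weight, both sides are polynomial in $c$. Their linear terms give (5) for $\log\mathfrak s$, with $D_i$ in place of $\partial_{B_i}$.

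Now take the homogeneous component of $\log\mathfrak s$ of degree $\mu$. It is a symmetry. Its matrix $B_i$ is the term of $\log S^{[i]}$ whose frequency satisfies $\lambda p_i=\mu$, or zero if there is no such term. Every term occurs in this way. ∎

**Theorem 2.14.** *If $(t_i,g_i)_i$ is critical, then no $t_i$ has a pole, and all $t_i$ converge for a suitable choice of uniformizer.*

*Proof.* By Lemma 2.11, it suffices to exclude poles. Suppose that there is one, and use the notation above. Take a relation
$$\sum_i\beta_i=0,\qquad\beta_i=\sum_{l,j}c_{ilj}\,\omega_{ilj},\qquad c_{ilj}\in E,$$
which by criticality involves every $i$. By (5), a symmetry satisfies
$$\big\langle\mathrm dG_i^{(j)}(t_i)-G_i^{(j+1)}(t_i)\,\mathrm dt_i,\ \Delta\big\rangle=\operatorname{ev}_i\big(\partial^j(\Xi z^LB_iz^{-L})\big),\tag{7}$$
where the right side is zero for $i\notin T$.

We first separate the indices. There is a finite-dimensional $\mathbb C$-space $V\subset\mathbb F$, independent of the symmetry, with $\langle\beta_i,\Delta\rangle\in Ve^{\lambda_it_i}$. Let $b$ be the coefficient of $x^{-k}$ in the degree of $\Delta$. If $B_i\ne0$, then $b=\lambda_ia_i\in a_i\Lambda$, and $e^{\lambda_it_i}$ has logarithmic derivative $bu_i$, where $u_i=a_i^{-1}\,\mathrm dt_i/\mathrm dx$.

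If $u_i=u_j$ with $i\ne j$, then $a_i/a_j\notin\mathbb Q$ because the $t_i$ are separated. In that case $a_i\Lambda\cap a_j\Lambda$ is finite. So, for $b$ outside a finite set, the $u_i$ with $B_i\ne0$ are distinct. Lemma 2.6 now gives
$$\langle\beta_i,\Delta\rangle=0\quad\text{for all }i,\text{ whenever }b\text{ lies outside a fixed finite set.}\tag{8}$$

Fix $i\in T$. Let $W_m\subset\mathbb F\otimes_E\Omega_{E/\mathbb C}$ be spanned by the entries of the forms in (7) with $j\le m$. By (1),
$$\dim W_m\le dm+O(1).$$
Up to factorials, the values (7) for $j\le m$ are the coefficients in $\xi$ of
$$e^{\lambda_it_i}\,\hat H(t_i+\xi)\,(t_i+\xi)^L\,B_i(\xi)\,(t_i+\xi)^{-L}\bmod\xi^{m+1}.$$
The factors around $B_i(\xi)$ are invertible, and only finitely many frequencies are excluded in (8). By Lemma 2.13 and Proposition 2.9, the symmetries in (8) therefore span a space of linear forms on $W_m$ of dimension at least $dm-O(1)$. So their common kernel in $W_m$ has bounded dimension.

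On the other hand, this kernel contains $\beta_i$. Apply to $\beta_i$ the operator given by the right side of (2) with $\delta=\mathrm d/\mathrm dx$. By (7) and the chain rule, this differentiates its pairing with each symmetry. So all iterates are again annihilated by the symmetries in (8). For fixed $i$, the forms $\omega_{ilj}$ are independent, because $g_i$ is differentially independent. The iterates have increasing orders, and hence give $m-O(1)$ independent elements of the kernel. This is a contradiction. ∎

### 2.5. Holomorphic arguments

We prove the following statement by induction on $n$.

> $(\mathrm F_n)$ If $t_1,\dots,t_n$ are separated holomorphic functions on a ball, and each $f_i$ is a differentially independent tuple from $\mathcal B$, then $(t_i,f_i)_i$ is free.

Assume $(\mathrm F_{n'})$ for all $n'<n$, and fix such $t_i$ and $f_i$. We first move to a generic point at infinity.

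Let $Z$ be the smallest closed analytic subset of $\mathbb C^n$ containing the image of $(t_1,\dots,t_n)$. It is irreducible and of positive dimension, hence unbounded. So there is an ultrafilter on $Z$ containing the complements of all bounded sets and of all proper analytic subsets. Let ${}^*\mathbb C$ be the corresponding ultrapower of $\mathbb C$, and let $\tau_i\in{}^*\mathbb C$ be the class of the $i$-th coordinate.

An entire function on $\mathbb C^n$ vanishes at $\tau$ if and only if it vanishes at $t$. Therefore
$$f(t_i)\mapsto f(\tau_i)\qquad(f\text{ meromorphic on }\mathbb C,\ i\le n)\tag{9}$$
defines an embedding of fields. At least one $\tau_i$ is infinite.

A *convex ring* is a subring $R$ with $\mathbb C\subset R\subset{}^*\mathbb C$ such that $|a|\le|b|$ and $b\in R$ imply $a\in R$. It is a valuation ring, and its maximal ideal $\mathfrak m_R$ consists of infinitesimals.

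**Lemma 2.15.** *After replacing each $\tau_i$ by $(\tau_i-c_i)/q_i$, for suitable $c_i\in\mathbb C$ and $q_i\in\mathbb Z\smallsetminus\{0\}$, the following hold.*

1. *Each $\tau_i$ is infinite or infinitesimal. We put $X_i=1/\tau_i$ or $X_i=\tau_i$, respectively.*
2. *Let $R$ be a convex ring and $I$ a set of indices such that none of the elements*
$$X_i,\qquad\tau_i-\tau_j\qquad(i,j\in I,\ i\ne j)\tag{10}$$
*lies in $\mathfrak m_R$. Then the $\tau_i$, $i\in I$, are units of $R$ with separated residues.*

*Proof.* Subtract from each finite $\tau_i$ its standard part. Call two infinitesimal coordinates equivalent if their ratio is infinitely close to a non-zero rational number. Call two infinite coordinates equivalent if $\tau_i-q\tau_j$ is finite for some $q\in\mathbb Q^\times$. Using a common denominator in each class, we can arrange that equivalent infinitesimal coordinates have ratio infinitely close to $1$, and that equivalent infinite coordinates have infinitesimal difference.

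In (2), each $\tau_i$ is a unit whose residue is not in $\mathbb C$. Suppose that $\tau_i-q\tau_j-c\in\mathfrak m_R$ with $i\ne j$. Then $q\ne0$. If $\tau_j$ is infinite, the two coordinates are equivalent, so $q=1$ and $c=0$. If $\tau_j$ is infinitesimal, so is $\tau_i$, and $c=0$. Then $\tau_i/\tau_j-q\in\mathfrak m_R$, so again $q=1$. In both cases $\tau_i-\tau_j\in\mathfrak m_R$, contrary to the hypothesis. ∎

Make the same replacement in $t_i$, and replace $f_i$ by $f_i(q_iz+c_i)$. This does not affect freeness. By taking a direct sum and using Lemma 2.8, choose a single Birkhoff system such that all $f_i$ are differentially algebraic over $\mathbb C\langle Y\rangle$.

We attach to each $i$ a $d$-tuple $g_i$ of functions.

- If $\tau_i$ is infinitesimal, $g_i$ is a differential transcendence basis chosen among the entries of $Y$.
- If $\tau_i$ is infinite, $g_i$ is such a basis among the entries of $H_\eta$, where $\eta$ is regular and within $\pi/4$ of $\arg\tau_i$.

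We make the same choice whenever $\tau_i-\tau_j$ is infinitesimal. The Laurent or asymptotic expansion of $g_i$ gives integers $\ell_j$ with
$$|g_i^{(j)}(z)|\le|X_i|^{-\ell_j}\qquad\text{for }|z-\tau_i|\le|X_i|/2.\tag{11}$$

The $\tau_i$ may approach their limits, and each other, at very different rates. The next proposition treats these rates one at a time.

**Proposition 2.16.** *For $R$ and $I$ as in Lemma 2.15(2), the image of the family $(\tau_i,g_i)_{i\in I}$ in $R/\mathfrak m_R$ is almost free.*

*Proof.* We use induction on $|I|$, the empty case being trivial. Let $\varepsilon$ be an element of least absolute value in (10). It is infinitesimal. Let $v(a)\in\mathbb R\cup\{\pm\infty\}$ be the standard part of $\log|a|/\log|\varepsilon|$, and put
$$R^-=\{v\ge0\}\ \subset\ R^+=\{v>-\infty\}\ \subset\ R.$$
Both are convex rings. The residue field $\mathbb K$ of $R^+$ is algebraically closed and valued by $v$, and its own residue field is that of $R^-$. The pair $R^+,I$ satisfies the hypothesis of Lemma 2.15(2). By (11), the family lies in $R^+$. Since $\mathfrak m_R\subset\mathfrak m_{R^+}$, it suffices to show that its image in $\mathbb K$ is almost free.

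Let $I_0=\{i\in I:v(X_i)>0\}$ and $I_1=I\smallsetminus I_0$. Choose a set $I'\subset I_1$ of representatives for the equivalence relation $v(\tau_i-\tau_j)>0$. Since $v(\varepsilon)=1$, we have $|I'|<|I|$.

Apply the induction hypothesis to $R^-,I'$. It gives $j_0$ such that the elements
$$\gamma_{i'lp}=g_{i'l}^{(j_0+p)}(\tau_{i'})\in\mathbb K\qquad(i'\in I',\ 1\le l\le d,\ p\ge0)$$
have algebraically independent residues. They therefore lie in a maximal subfield $\mathbf k\supset\mathbb C$ of the valuation ring of $\mathbb K$, and $\mathbf k$ maps isomorphically onto the residue field. By Kaplansky's embedding theorem [Ka], $\mathbb K$ embeds over $\mathbf k$, as a valued field, into the complete field of Hahn series $\mathbf k((\varepsilon^{\mathbb R}))$. We work in this field.

For $i\in I_0$, the element $g_i^{(j)}(\tau_i)$ is the sum of the Laurent or asymptotic series of $g_i^{(j)}$ at $X_i$, because the valuations of the remainders tend to infinity. This series has complex coefficients. For $i\in I_1$ with representative $i'$, put $u_i=\tau_i-\tau_{i'}$. Taylor's formula and (11) give
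$$y_{ilj}:=g_{il}^{(j_0+j)}(\tau_i)=\sum_{p\ge0}\gamma_{i',l,j+p}\,\frac{u_i^p}{p!}.$$
By Lemma 2.4(1), it is enough to prove freeness of the family formed by $(\tau_i,g_i)_{i\in I_0}$ together with the $u_i,y_{ilj}$ for $i\in I_1$.

*No relation involves $I_1$.* Fix $i',l,p$. Choose a $\mathbb C$-derivation of $\mathbf k$ sending $\gamma_{i'lp}$ to $1$ and all other $\gamma$'s to $0$. Extend it coefficientwise to Hahn series; the extension is continuous. If $i$ is represented by $i'$, its pairing with $\omega_{ilj}$ is
$$\frac{\mathrm d^j}{\mathrm du^j}\Big(\frac{u^p}{p!}\Big)\Big|_{u=u_i}.$$
It annihilates all other contact forms of the family. The $u_i$ in one class are distinct in $\mathbb K$, and $p$ is arbitrary. By Hermite interpolation, every coefficient with $i\in I_1$ in a relation is zero.

*The family $(\tau_i,g_i)_{i\in I_0}$ is free.* Otherwise take a critical subfamily, involving the indices $I_2\subset I_0$. Let $\mathcal O$ be the ring of values of complex formal power series at $(X_i)_{i\in I_2}$. It is a complete Noetherian local domain of some dimension $e\ge1$, and so is finite over a subring $\mathbb C[[x_1,\dots,x_e]]$.

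The derivations $\partial/\partial x_p$ extend to its fraction field. They map $\mathcal O$ into a finitely generated $\mathcal O$-module, so they obey the chain rule for power series by Krull's intersection theorem. They are thus contact derivations with independent vectors of values on $(\tau_i)_{i\in I_2}$. Lemma 2.4(3) gives $e=1$.

The normalization of $\mathcal O$ is therefore $\mathbb C[[x]]$, and we obtain a critical family in $\mathbb C((x))$. Its arguments are separated by Lemma 2.15. By Theorem 2.14, they have no poles and may be assumed convergent. Since some $\tau_i$ is infinite, $|I_2|<n$. This contradicts $(\mathrm F_{|I_2|})$. ∎

We can now complete the induction and prove the main theorem.

**Theorem 2.17 (Ax–Schanuel).** *Let $t_1,\dots,t_n$ be separated holomorphic functions on a connected complex manifold. For each $i$, let $f_{i1},\dots,f_{id_i}\in\mathcal B$ be differentially independent, where $d_i\ge1$. Then, for every $m\ge0$,*
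$$\operatorname{trdeg}_{\mathbb C}\mathbb C\big(t_i,\ f_{il}^{(j)}(t_i)\ :\ i\le n,\ l\le d_i,\ 0\le j\le m\big)\ \ge\ (m+1)\sum_id_i+\operatorname{rank}(\mathrm dt_1,\dots,\mathrm dt_n),$$
*where the rank is taken at a generic point.*

*Proof.* We may restrict to a ball and keep the notation above. Apply Proposition 2.16 with $R={}^*\mathbb C$ and $I=\{1,\dots,n\}$. It shows that the $(J_mg_i)(\tau_i)$ generate a field of transcendence degree at least $ndm-O(1)$.

By Lemma 2.8, $H_\eta=YPe^{-Mz}z^{-L}$ with $P$ rational in $e^{2\pi\mathrm iz}$. So this field is contained in the one generated by the $(J_mY)(\tau_i)$ and finitely many elements independent of $m$. By (9),
$$\operatorname{trdeg}\mathbb C\big((J_mY)(t_i):i\le n\big)\ge ndm-O(1).$$

Lemma 2.5, with $F_i=\mathbb C\langle Y,f_i\rangle$, shows that $(t_i,f_i)_i$ is almost free. A generic constant vector field on the ball is a contact derivation that annihilates no $t_i$. So the family is free by Lemma 2.4(2), which proves $(\mathrm F_n)$. The inequality follows from Lemma 2.4(1), since all partial derivatives are contact derivations. ∎

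**Remark 2.18.** Some growth condition is necessary. The function $f(z)=\Gamma(e^{2\pi\mathrm iz})$ is differentially transcendental and solves $y(z+1)=y(z)$. The functions $t_1=\frac1{2\pi\mathrm i}\log u$ and $t_2=\frac1{2\pi\mathrm i}\log(u+1)$ are separated, but $f(t_2)=uf(t_1)$. The transcendence degree in the theorem is then only $m+O(1)$.

## 3. Applications and examples

### 3.1. General results

We begin with the geometric form of Theorem 2.17.

**Corollary 3.1.** *Let $f_1,\dots,f_n\in\mathcal B$ be differentially transcendental, and let $V\subset\mathbb C^{2n}$ be an algebraic variety. Let $W$ be an irreducible component of the intersection of $V$ with the graph of $(z_1,\dots,z_n)\mapsto(f_1(z_1),\dots,f_n(z_n))$. If $\dim W>\dim V-n$, then on $W$ either some $z_i$ is constant, or $z_i=qz_j+c$ for some $i\ne j$, $q\in\mathbb Q^\times$ and $c\in\mathbb C$.*

*Proof.* Otherwise the coordinates $z_i$ are separated on the smooth part of $W$. Theorem 2.17 with $m=0$ then gives $\dim V\ge n+\dim W$. ∎

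**Corollary 3.2.** *In Theorem 2.17, suppose that the $t_i$ are differentially algebraic functions of one variable. Then the functions $f_{il}\circ t_i$ are differentially independent over the field of all differentially algebraic meromorphic functions on their domain.*

*Proof.* The field $\mathbb C\langle t_1,\dots,t_n\rangle$ has finite transcendence degree. Over it, $J_m(f_i\circ t_i)$ generates $(J_mf_i)(t_i)$ by the chain rule. By Theorem 2.17 and (1), the $f_{il}\circ t_i$ are differentially independent over $\mathbb C$. They remain so over every differentially algebraic extension. ∎

### 3.2. Non-commuting parameters and several shifts

**Corollary 3.3.** *Let $f\in\mathcal B$ be differentially transcendental, and let $\sigma\in\mathbb C(z)$ be non-constant. Suppose that no iterate of $\sigma$ has the form $qz+c$ with $q\in\mathbb Q$. Then $f,\ f\circ\sigma,\ f\circ\sigma\circ\sigma,\dots$ are differentially independent over $\mathbb C(z)$.*

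*Proof.* A relation $\sigma^{\circ i}=q\,\sigma^{\circ j}+c$ with $i>j$ gives $\sigma^{\circ(i-j)}=qz+c$. So $z$ and the iterates of $\sigma$ are separated. Apply Corollary 3.2 to finitely many of them on a disc without poles. ∎

This covers every rational map of degree at least two. We now turn to the formal setting of [ADH, ADHW].

**Theorem 3.4.** *For $i\le n$, let $f_i\in\mathbb C((1/z))\smallsetminus\mathbb C(z)$ be a coordinate of a Laurent series solution of a Birkhoff system. If $t_1,\dots,t_n\in\mathbb C((x))$ are separated and have poles, then*
$$\operatorname{trdeg}\mathbb C\big(t_i,\ f_i^{(j)}(t_i):i\le n,\ 0\le j\le m\big)\ge n(m+1)+1.$$
*In particular, let $h_1,\dots,h_n\in\mathbb C^\times$ have pairwise irrational ratios. Let $\varphi_i\in\mathbb C((1/z))\smallsetminus\mathbb C(z)$ be a coordinate of a Laurent series solution of $y(z+h_i)=A_i(z)y(z)$, with $A_i$ as in Definition 2.1. Then $\varphi_1,\dots,\varphi_n$ are differentially independent over $\mathbb C(z)$.*

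*Proof.* Each $f_i$ is differentially transcendental by [ADH, Thm. 1.2]. Pass to the direct sum of the systems. If $y$ is a Laurent series solution, then $g=\hat H^{-1}y$ solves $g(z+1)=e^M(1+1/z)^Lg(z)$. The Laurent series solutions of this equation form a finite-dimensional $\mathbb C$-space stable under $\mathrm d/\mathrm dz-M-L/z$. So $g$ is differentially algebraic, and $f_i$ is differentially algebraic over $\mathbb C\langle\hat H\rangle$.

Let each $g_i$ be a differential transcendence basis among the entries of $\hat H$. By Theorem 2.14, $(t_i,g_i)_i$ has no critical subfamily, so it is free. Lemmas 2.5 and 2.4, with the contact derivation $\mathrm d/\mathrm dx$, give the inequality. For the last assertion, take $x=1/z$, $f_i(z)=\varphi_i(h_iz)$ and $t_i=z/h_i$. ∎

### 3.3. Example

**Example 3.5.** Fix $a>1$ and regard the Legendre function as a function of its degree:
$$P(z)=P_z(a)=\frac1\pi\int_0^\pi\big(a+\sqrt{a^2-1}\,\cos u\big)^z\,\mathrm du.$$
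It is entire, bounded in vertical strips, and satisfies
$$(z+1)P(z+1)=(2z+1)aP(z)-zP(z-1).$$
The characteristic roots $a\pm\sqrt{a^2-1}$ are distinct and non-zero, so $P\in\mathcal B$.

By [Dr], a differentially algebraic meromorphic solution of a linear difference equation over $\mathbb C(z)$ is a finite sum of exponentials multiplied by rational functions of $z$ with periodic coefficients. On a suitable real arithmetic progression, it is therefore a sum of exponentials with rational function coefficients. This is incompatible with the asymptotic formula $P(z)\sim cz^{-1/2}(a+\sqrt{a^2-1})^z$, $c>0$. So $P$ is differentially transcendental.

By Corollary 3.2, the functions
$$P(z),\quad P(\sqrt2\,z),\quad P(\sqrt3\,z),\quad P(z^2),\quad P(1/z),\quad P(e^z),\quad P(\log z)$$
and all their derivatives are algebraically independent over the differentially algebraic functions. The identity $P(-1-z)=P(z)$ shows that separation cannot be omitted.

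## References

[ADH] B. Adamczewski, T. Dreyfus, C. Hardouin, Hypertranscendence and linear difference equations, *J. Amer. Math. Soc.* 34 (2021).

[ADHW] B. Adamczewski, T. Dreyfus, C. Hardouin, M. Wibmer, Algebraic independence and linear difference equations, *J. Eur. Math. Soc.* 26 (2024).

[Ax] J. Ax, On Schanuel's conjectures, *Ann. of Math.* 93 (1971).

[BCFN] D. Blázquez-Sanz, G. Casale, J. Freitag, J. Nagloo, A differential approach to Ax–Schanuel, I, arXiv:2102.03384.

[BF] B. L. J. Braaksma, B. F. Faber, Multisummability for some classes of difference equations, *Ann. Inst. Fourier* 46 (1996).

[Bi] G. D. Birkhoff, General theory of linear difference equations, *Trans. Amer. Math. Soc.* 12 (1911).

[Bo] A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.

[DP] L. Di Vizio, F. Pellarin, The Carlitz module and a differential Ax–Lindemann–Weierstrass theorem for the Euler gamma function, arXiv:2508.21237.

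[Dr] T. Dreyfus, Hypertranscendence and linear difference equations, the exponential case, arXiv:2212.00388.

[Ec] J. Écalle, *Les fonctions résurgentes* I–III, Publ. Math. Orsay, 1981–1985.

[EP] S. Eterović, A. Padgett, Some equations involving the Gamma function, *Trans. Amer. Math. Soc.* 378 (2025).

[EPZ] S. Eterović, A. Padgett, R. Zhao, Bialgebraic varieties of the Gamma function, arXiv:2509.24982.

[HS] C. Hardouin, M. F. Singer, Differential Galois theory of linear difference equations, *Math. Ann.* 342 (2008).

[Ka] I. Kaplansky, Maximal fields with valuations, *Duke Math. J.* 9 (1942).

[Ko] E. R. Kolchin, *Differential Algebra and Algebraic Groups*, Academic Press, 1973.

[MR] B. Malgrange, J.-P. Ramis, Fonctions multisommables, *Ann. Inst. Fourier* 42 (1992).

[OW] A. Ovchinnikov, M. Wibmer, σ-Galois theory of linear difference equations, *Int. Math. Res. Not.* (2015).

[PS1] M. van der Put, M. F. Singer, *Galois Theory of Difference Equations*, Lecture Notes in Math. 1666, Springer, 1997.

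[PS2] M. van der Put, M. F. Singer, *Galois Theory of Linear Differential Equations*, Springer, 2003.

[PT] J. Pila, J. Tsimerman, Ax–Schanuel for the $j$-function, *Duke Math. J.* 165 (2016).

[Ro] A. Robinson, Function theory on some nonarchimedean fields, *Amer. Math. Monthly* 80 (1973).

[RSS] J.-P. Rolin, F. Sanz, R. Schäfke, Quasi-analytic solutions of analytic ordinary differential equations and o-minimal structures, *Proc. London Math. Soc.* 95 (2007).
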